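\documentclass[twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\uc}[1]{\overset{#1}{\circ}}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[Symplectic $4$-manifolds with $b_2^+=1$ and $\pi_1=\Z/2\Z$]{Infinitely many symplectic $4$-manifolds of general type \\ with $b_2^+=1$ and $\pi_1=\Z/2\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 57K43; Secondary 14J29, 57K41, 57R55}

\keywords{Rational blow-down, link surgery, Seiberg--Witten invariant, surface of general type}

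\begin{abstract}
For each $1\le d\le 6$ we construct infinitely many minimal symplectic $4$-manifolds with $b_2^+=1$, $K^2=d$, and $\pi_1=\Z/2\Z$ which are homeomorphic but pairwise non-diffeomorphic. None of them admits a complex structure. So the finiteness theorem for surfaces of general type with $p_g=0$ fails for symplectic manifolds, even within the homeomorphism type of such a surface.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the symplectic counterparts of minimal surfaces of general type with $p_g=0$: closed minimal symplectic $4$-manifolds with $b_2^+=1$, $K^2>0$, and $K\cdot[\omega]>0$. Many examples with small fundamental group are known in both categories. Complex surfaces with $\pi_1=\Z/2\Z$ are due to Barlow~\cite{Barlow} for $K^2=1$, to Keum and Y.~Lee for $K^2\le 3$ (see \cite{KLP}), and to H.~Park~\cite{Park} for $K^2=4$. Szab\'o~\cite{Szabo} has recently found simply connected ones with $K^2=5,6$. H.~Park also obtained a symplectic example with $K^2=5$ and $\pi_1=\Z/2\Z$, and asked whether it has a complex structure. See \cite{AP,BSS} for symplectic examples with larger $K^2$.

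A basic problem is to decide how much larger the symplectic class is than the complex one. By Gieseker~\cite{Gieseker}, the complex surfaces fall into finitely many diffeomorphism types. Infinite families of exotic smooth structures in this range go back to Fintushel and Stern~\cite{FS-node}; see \cite{BKZ,BSS,Baykur} for exotic structures with $\pi_1=\Z/2\Z$. As far as we know, however, no homeomorphism type with $b_2^+=1$ and $K^2>0$ has been shown to carry infinitely many \emph{symplectic} smooth structures. The usual source of such families, surgery along a symplectic torus of square zero, is not available. Such a torus would be orthogonal to $K$, and $K^{\perp}$ is negative definite. Moreover, Stipsicz and Szab\'o~\cite[Corollary~4.4]{SS} proved in the simply connected case that Seiberg--Witten invariants can separate only finitely many symplectic manifolds in this range.

We show that finiteness fails for the smallest nontrivial fundamental group.

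\begin{theorem}\label{thm-main}
For each $1\le d\le 6$ there are infinitely many pairwise non-diffeomorphic minimal symplectic $4$-manifolds $X_1,X_2,\dotsc$ with $b_2^+=1$, $K^2=d$, $K\cdot[\omega]>0$, and $\pi_1=\Z/2\Z$. None of them admits a complex structure.
\end{theorem}

The proof rests on a family of fibered two-component links $L_n$ with an involution exchanging the components. The Newton polygon of the Alexander polynomial of $L_n$ is a fixed square. Two opposite corners have coefficient $\pm1$, as fiberedness requires, while the coefficients at the other two grow with $n$. The link surgery manifold of Fintushel and Stern~\cite{FS-links} has a free involution, whose quotient is symplectic with $b_2^+=1$ and $K^2=0$. In the quotient we find a symplectic sphere made of a section, a punctured spanning disk of one component of $L_n$, and several Lefschetz thimbles. A rational blow-down of a chain containing this sphere raises $K^2$ to $d$. On the universal cover exactly the four corners survive as basic classes.

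Several ideas are borrowed. Thimbles were used to produce spheres for rational blow-downs of knot surgery manifolds in \cite{FS-node}. McMullen and Taubes~\cite{MT} exploited the different vertices of the Newton polytope of a link. Manifolds with $\pi_1=\Z/2\Z$ are distinguished through their double covers in \cite{LLP,BKZ,BSS}. The symplectic form comes from a variant of the argument of Thurston and Gompf~\cite[\S10.2]{GS}.

Combining Theorem~\ref{thm-main} with the topological classification of Hambleton and Kreck~\cite{HK}, we obtain the following.

\begin{theorem}\label{thm-main2}
Let $M$ be a closed oriented smooth $4$-manifold with $b_2^+=1$, $3\le b_2^-\le 8$, and $\pi_1=\Z/2\Z$. Then $M$ is homeomorphic to infinitely many pairwise non-diffeomorphic minimal symplectic $4$-manifolds without complex structures.
\end{theorem}

This applies to every minimal surface of general type with $p_g=0$, $K^2\le6$, and $\pi_1=\Z/2\Z$, and to the symplectic manifold of \cite{Park}.

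\section{Main construction}\label{section:Construction}

\subsection*{An elliptic fibration}
Let $T^2=\R^2/\Z^2$ have coordinates $(m,s)$. A vanishing cycle $a\in\Z^2$ has monodromy $t_a(b)=b+\det(a,b)a$. We have
\begin{equation}\label{equation:monodromy}
t_{(1,2)}\,t_{(1,0)}^2\,t_{(1,-2)}
=\begin{pmatrix}-1&1\\-4&3\end{pmatrix}
\begin{pmatrix}1&2\\0&1\end{pmatrix}
\begin{pmatrix}3&1\\-4&-1\end{pmatrix}
=\begin{pmatrix}1&0\\8&1\end{pmatrix}
=t_{(0,1)}^{-8}.
\end{equation}
This relation defines a genus one Lefschetz fibration $f:E\to S^2$ with four nodal fibers and one $I_8$-fiber. We build it by gluing the holomorphic Tate models of the singular fibers to a flat $T^2$-bundle, using fiberwise group isomorphisms. So $f$ is holomorphic near the singular fibers, the smooth fibers are groups, and there is a zero section $\Sigma$. Since $f$ has twelve critical points, $E$ is the rational elliptic surface $E(1)$ with its usual fiber, and $\Sigma^2=-1$ \cite[Chapter~8]{GS}. Let $A_1,\dotsc,A_8$ be the components of the $I_8$-fiber in cyclic order, with $A_1$ meeting $\Sigma$.

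Let $\D\subset S^2$ be the complement of a small open disk of regular values. Then $E_0=f^{-1}(\D)$ is simply connected, and $\partial E_0=\partial\D\times T^2$. The factorization \eqref{equation:monodromy} comes with disjoint paths $\gamma_0,\gamma_1,\gamma_2,\gamma_5,\gamma_6$ from the critical values to $\partial\D$. Here $\gamma_0$ starts at the $I_8$-fiber, and the vanishing cycles are
\[
(0,1),\quad (1,2),\quad (1,0),\quad (1,0),\quad (1,-2).
\]
We add two paths given by Hurwitz moves. The path $\gamma_3$ has the same initial point as $\gamma_1$ and runs on the other side of $\gamma_2$. The path $\gamma_4$ has the same initial point as $\gamma_6$ and runs on the other side of $\gamma_5$. The seven paths are disjoint apart from these initial points. Along $\gamma_3$ and $\gamma_4$, the oriented vanishing cycles of $\gamma_1$ and $\gamma_6$ arrive at $\partial\D$ as
\begin{equation}\label{equation:Hurwitz}
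t_{(1,0)}^{-1}(1,2)=-(1,-2),\qquad t_{(1,0)}(1,-2)=-(1,2).
\end{equation}
So for $1\le i\le6$ the vanishing cycle of $\gamma_i$ is $\pm(1,j_i)$, where
\[
(j_1,\dotsc,j_6)=(2,0,-2,2,0,-2).
\]

Let $\Theta_i$ be the thimble over $\gamma_i$ swept out by parallel transport of the circle $\{s=j_im+\frac12\}$. It is disjoint from $\Sigma$. Near a nodal fiber the smooth fibers are $\C^*/q^{\Z}$, with coordinate $w$, and the transported circle is $\{|w|^2=|q|\}$. The node has coordinates $(w,w')$ with $ww'=q$. We let $\gamma_3,\gamma_4$ start along the negative real $q$-axis, and $\gamma_1,\gamma_2,\gamma_5,\gamma_6$ along the positive one. The thimbles are then smooth disks, given at the node by $w'=-\overline{w}$ and $w'=\overline{w}$ respectively.

Fix $d$ and choose a set $I$ of thimbles from the following table.
\[
\begin{array}{c|c|c|c|c|c}
d & I & k & c & p & \nu_n\\ \hline
1 & \{1,2,6\} & 3 & 0 & 2 & n^2\\
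2 & \{1,2,3\} & 3 & 1 & 4 & n^2\\
3 & \{1,2,3,5\} & 4 & 1 & 5 & 2n^2\\
4 & \{1,3,4,6\} & 4 & 2 & 7 & 2n^2\\
5 & \{1,2,3,4,6\} & 5 & 2 & 8 & n^4\\
6 & \{1,2,3,4,5,6\} & 6 & 2 & 9 & 2n^4
\end{array}
\]
Here $k=|I|$, and $c$ is the number of pairs $\{1,3\}$, $\{4,6\}$ contained in $I$. The last column is used in Section~\ref{section:SW}. In each row
\begin{equation}\label{equation:numbers}
\sum_{i\in I}j_i=0,\qquad p=k-1+2c,\qquad d=p-1-c.
\end{equation}
Choose oriented coordinates $(r,l)\in[0,3]\times\R/\Z$ on a collar of $\partial\D=\{r=3\}$ so that $\gamma_i$ is $\{l=l_i\}$ there for $i\in I$, where the $l_i$ are the $k$ multiples of $1/k$. Over the collar, $E_0$ has coordinates $(r,l,m,s)$.

\subsection*{A family of links}
Consider
\[
N^0=\{(u,v,z)\in\C^3 \mid u+v=2z^k,\ |uv|=1,\ |u|\le3,\ |v|\le3\}.
\]
This is the exterior of the $(2,2k)$-torus link, cut out by $uv=0$ in the plane $\{u+v=2z^k\}\cong\C^2$. Put $\theta_1=\frac{1}{2\pi}\arg u$, $\theta_2=\frac{1}{2\pi}\arg v$, and $\theta=\theta_1+\theta_2$. The map $\theta:N^0\to\R/\Z$ is a fibration with fiber $F=\{uv=1\}$. The flow
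\[
(u,v,z)\longmapsto(e^{2\pi ikt}u,\ e^{2\pi ikt}v,\ e^{2\pi it}z)
\]
has first return map $\rho(u,v,z)=(-u,-v,\zeta z)$ on $F$, where $\zeta=e^{\pi i/k}$. The involution $\tau(u,v,z)=(v,u,z)$ preserves $\theta$ and the flow, and it exchanges the two boundary tori.

Near the boundary torus $\partial_1=\{|u|=1/3\}$ we use the coordinates
\[
r=9|u|,\qquad l=\tfrac1{2\pi}\arg\bigl(z(1+u/v)^{-1/k}\bigr),\qquad m=\theta_1,
\]
with the principal branch of the root. Then $\theta_2=kl$, the flow is generated by $\partial_l+k\partial_m$, and the $m$-circles are meridians. Choose an area form on $F$ which is invariant under $\rho$ and $\tau$ and equals $2k\,dr\wedge dl$ near $\partial_1$. It extends to a closed $2$-form $\Omega$ on $N^0$ whose kernel is tangent to the flow. Near $\partial_1$,
\begin{equation}\label{equation:collar}
\Omega=dr\wedge(k\,dl-dm),\qquad d\theta=dm+k\,dl.
\end{equation}

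Let $D_1=\{u>0\}$ and $D_2=\{v>0\}=\tau(D_1)$. Both are transverse to the flow, so $\Omega$ restricts to an area form on each. The function $\xi=z/u^{1/k}$ identifies $D_1$ with $\{\frac19\le|2\xi^k-1|\le9\}$. Thus $D_1$ is a disk with $k$ holes, whose outer boundary lies on $\partial_1$. Near $\partial_1$ we have $D_1=\{m=0\}$ and $D_2=\bigcup_{i\in I}\{l=l_i\}$. The set
\[
D_1\cap D_2=D_1\cap F=D_2\cap F
\]
consists of $k$ arcs, which join the outer boundary of $D_1$ to the $k$ holes. Let $P$ be $F$ cut along these arcs.

The function $z$ presents $F$ as a double cover of a disk containing the unit disk, with involution $\tau$ and branch points $\zeta^j$. The $k$ arcs are the preimages of the slits $\{z^k\ge1\}$. So $P$ is a double cover of the slit disk branched at the $k$ odd powers of $\zeta$. For $1\le j\le k-1$ let $\sigma_j$ be the positive half twist along the chord $[\zeta^{2j-1},\zeta^{2j+1}]$. It lifts to the Dehn twist along a $\tau$-invariant circle $a_j\subset P$, and the $a_j$ form a basis of $H_1(P)$. We compose mapping classes from right to left. For $n\ge1$ put
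\begin{equation}\label{equation:braid}
\beta_n=
\begin{cases}
\sigma_1^n\sigma_2^{-n} & (k=3),\\
\sigma_3^{-2}\sigma_1^n\sigma_2^{-n} & (k=4),\\
\sigma_1^n\sigma_3^n\sigma_2^{-n}\sigma_4^{-n} & (k=5),\\
\sigma_5^{-2}\sigma_1^n\sigma_3^n\sigma_2^{-n}\sigma_4^{-n} & (k=6).
\end{cases}
\end{equation}
Let $\psi$ be the corresponding product of Dehn twists. We take the twists to preserve $\Omega$, to commute with $\tau$, and to have support in the interior of $P$.

Cut $N^0$ along $F$ and reglue by $\psi$, so that the first return map becomes $\rho\psi$. Call the result $N$. The forms $\Omega$ and $d\theta$, the involution $\tau$, and the surfaces $D_1,D_2$ all pass to $N$. Nothing changes near the boundary.

\begin{lemma}\label{lemma:link}
Filling $\partial N$ along the meridians gives $S^3$. Hence $N$ is the exterior of a two-component link $L_n\subset S^3$.
\end{lemma}

\begin{proof}
Before regluing, the quotient of $S^3$ by $\tau$ is a $3$-sphere with coordinates $(z,uv)$, and the branch locus is $\{uv=z^{2k}\}$. This is the closure of the $2k$-braid $\hat\delta$ which rotates each $\zeta^j$ to $\zeta^{j+1}$. So the filling of $N$ is the double cover of $S^3$ branched along the closure of $\hat\delta\beta_n$. We claim that this closure is an unknot.

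Let $\delta_k=\sigma_1\dotsm\sigma_{k-1}$ be the rotation of the polygon on the odd powers of $\zeta$. By the band relations~\cite{BKL}, we have $\hat\delta=\epsilon\delta_k$, where $\epsilon$ is the product of the half twists along the $k$ disjoint chords $[\zeta^{2j},\zeta^{2j+1}]$. Each of these half twists is a Markov stabilization. So $\hat\delta\beta_n$ has the same closure as the $k$-braid $\delta_k\beta_n$.

We have $\delta_k\sigma_j=\sigma_{j+1}\delta_k$ for $j\le k-2$. If $k$ is odd, this gives $\delta_k\beta_n=g^n\delta_kg^{-n}$, with $g=\sigma_2$ or $g=\sigma_2\sigma_4$. The closure of $\delta_k$ is an unknot. If $k$ is even, then $\delta_k\sigma_{k-1}^{-2}=\delta_{k-1}\sigma_{k-1}^{-1}$, and one more destabilization reduces the claim to the odd case.
\end{proof}

\subsection*{The rational blow-down}
Let $s$ be the coordinate on $S^1=\R/\Z$. Let $V$ be the quotient of $N\times S^1$ by the free involution $(x,s)\mapsto(\tau x,s+\frac12)$, oriented by $\Omega\wedge d\theta\wedge ds$. Its boundary is $\partial_1\times S^1$. We glue by means of the coordinates $(r,l,m,s)$ to obtain
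\[
Y=E_0\cup V.
\]
By \eqref{equation:collar} the orientations agree. There is a connected double cover
\[
\overline{Y}=E_0\cup(N\times S^1)\cup E_0.
\]
It is simply connected, because $E_0$ is simply connected and $\pi_1(N)$ is normally generated by the meridians. Therefore $\pi_1(Y)=\Z/2\Z$. Since $e(\overline Y)=24$ and $\sign(\overline Y)=-16$, we have $b_2^+(Y)=1$ and $b_2^-(Y)=9$.

Choose a smooth map $h:D_1\to S^1$ such that
\begin{enumerate}[(i)]
\item $h=0$ near $\partial_1$ and on $D_1\cap D_2$;
\item $h\circ\tau=j_im$ on the annulus $\{l=l_i\}$ of $D_2$ near $\partial_1$, for each $i\in I$.
\end{enumerate}
The arcs $D_1\cap D_2$ cut $D_1$ into a disk. The prescribed map has degree $\pm\sum_{i\in I} j_i=0$ on the boundary of this disk, so $h$ exists. By (i), the graph of $h$ is disjoint from its image under the involution. It therefore embeds in $V$. Its boundary in $\partial V$ consists of the circles
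\[
\{m=s=0\}\qquad\text{and}\qquad\{l=l_i,\ s=j_im+\tfrac12\},\quad i\in I.
\]
These bound the disks $\Sigma\cap E_0$ and $\Theta_i$. So
\[
S=\operatorname{graph}(h)\cup(\Sigma\cap E_0)\cup\bigcup_{i\in I}\Theta_i
\]
is an immersed sphere in $Y$ with $c$ double points. We orient it so that $\Omega$ is positive on the graph. By \eqref{equation:collar}, $\Sigma$ then has its usual orientation, and every thimble is oriented by $-dr\wedge dm$ in the collar.

The double points are positive. Indeed, the planes $w'=\overline w$ and $w'=-\overline w$ intersect negatively when both are oriented by $w$. By the minus signs in \eqref{equation:Hurwitz}, exactly one of them has that orientation in $S$.

The field $\partial_s$ is nowhere tangent to the graph of $h$. With respect to it, the normal bundle of $\Sigma\cap E_0$ has relative Euler number $\Sigma^2=-1$. The same holds for each thimble, since $\partial_s$ gives the fiber framing of the vanishing cycle. So the normal Euler number of $S$ is $-1-k$.

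Blow up the double points, and let $S'$ be the proper transform of $S$ in $Z=Y\sharp c\,\overline{\mathbb{CP}^2}$. Then $S'^2=-1-k-2c=-(p+2)$. The spheres $S',A_1,\dotsc,A_{p-2}$ form the chain
\[
C_p:\ \uc{-(p+2)}-\uc{-2}-\dotsb-\uc{-2}
\]
of length $p-1$. We also write $C_p$ for its regular neighborhood. Let $X_n$ be the rational blow-down~\cite{FS-blowdown}, in which $C_p$ is replaced by the rational ball $B_p$. By \eqref{equation:numbers},
\begin{equation}\label{equation:invariants}
b_1(X_n)=0,\quad b_2^+(X_n)=1,\quad b_2^-(X_n)=9-d,\quad (2e+3\sign)(X_n)=d.
\end{equation}
We prove in Section~\ref{section:symplectic} that $X_n$ is symplectic, and in Section~\ref{section:SW} that the $X_n$ are minimal and distinct. Here we compute the fundamental group.

\begin{proposition}\label{proposition:pi_1}
The image of $\pi_1(\partial C_p)$ in $\pi_1(Z\setminus C_p)$ is trivial. Hence $\pi_1(X_n)=\pi_1(Z\setminus C_p)=\Z/2\Z$.
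\end{proposition}

\begin{proof}
The group $\pi_1(\partial C_p)=\Z/p^2\Z$ is generated by a meridian $\alpha$ of the last sphere of the chain. If $p\le8$, the sphere $A_{p-1}$ meets the chain transversely in a single point, which lies on the last sphere. So $\alpha$ is null-homotopic in $Z\setminus C_p$.

Let $p=9$. Let $U$ be a fibered neighborhood of the $I_8$-fiber, and let $U^\circ$ be the complement of $\Sigma\cup A_1\cup\dotsb\cup A_7$ in $U$. A deleted neighborhood of these curves in $U$ has fundamental group $\langle\alpha\rangle\cong\Z$, and the meridian of $A_1$ is $\alpha^7$. The rest of $A_8$ is an annulus joining a meridian of $A_7$ to the inverse of a meridian of $A_1$. Therefore
\[
\pi_1(U^\circ)=\langle\alpha,b\mid b\alpha b^{-1}=\alpha^{-7}\rangle,
\]
where $b$ maps to a generator of $\pi_1(U)=\Z^2/\langle(0,1)\rangle$. In $\pi_1(Z\setminus C_9)$ we have $\alpha^{81}=1$, so $b$ normalizes $\langle\alpha\rangle$ there.

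Move the circle $\partial\Theta_1$ through smooth fibers, first along $\partial\D$ to the adjacent endpoint of $\gamma_0$, and then along $\gamma_0$ into $U^\circ$. Once it has left $\Theta_1$, it stays disjoint from the chain. Its class $(1,2)$ generates $\pi_1(U)$, so in $\pi_1(Z\setminus C_9)$ it represents an element $b^{\pm1}\alpha^i$. It is also freely homotopic into $\partial C_9$, so $(b^{\pm1}\alpha^i)^{81}=1$. Conjugating $\alpha$ by this element $81$ times, we see that the order of $\alpha$ divides $(-7)^{81}-1$. This integer is prime to $3$. Hence $\alpha=1$.

The second assertion follows from Van Kampen's theorem, because $C_p$ is simply connected and $\pi_1(\partial B_p)\to\pi_1(B_p)$ is onto.
\end{proof}

\section{Existence of a symplectic structure}\label{section:symplectic}

Our goal in this section is the following result.

\begin{theorem}\label{theorem:symplectic}
The manifold $X_n$ has a symplectic structure compatible with its orientation.
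\end{theorem}

We use the symplectic version of the rational blow-down.

\begin{proposition}[Symington~\cite{Symington}]\label{proposition:Symington}
If the spheres of a chain $C_p$ in a symplectic $4$-manifold are symplectic and meet orthogonally, then the rational blow-down is symplectic.
\end{proposition}

A positive transverse intersection of symplectic surfaces can be made orthogonal by a local isotopy through symplectic surfaces~\cite[Lemma~2.3]{Gompf}. An orthogonal double point can be blown up symplectically. So Theorem~\ref{theorem:symplectic} is a consequence of the next proposition.

\begin{proposition}\label{proposition:form}
There is a symplectic form on $Y$, compatible with the orientation, which is positive on $S$ and on $A_1,\dotsc,A_8$.
\end{proposition}

The thimbles lie over arcs, so a form pulled back from the base gives them no area. We deal with them first.

\begin{lemma}\label{lemma:eta}
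There is a closed $2$-form $\eta$ on $E_0$ such that
\begin{enumerate}[\upshape(a)]
\item $\eta$ is positive on the fibers of $f$ and tames the complex structure near the critical points;
\item $\eta=(dm+k\,dl)\wedge ds$ on $\{r\ge2\}$;
\item $\eta$ is positive on $\Theta_i\setminus\{r>1\}$ for each $i\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H^3(E_0,\partial E_0;\R)\cong H_1(E_0;\R)=0$, the form $(dm+k\,dl)\wedge ds$ on the collar extends to a closed form $\eta_0$ on $E_0$. It has integral $1$ on a fiber. After adding Thom forms of $A_1,\dotsc,A_7$ with suitable coefficients, we may assume that it has integral $1/8$ on each $A_i$.

Cover $\D$ by open sets $U_\lambda$, one being the collar and the others small disks disjoint from $\{r\ge2\}$. We arrange that each critical value has a neighborhood meeting only one $U_\lambda$. On $f^{-1}(U_\lambda)$ there is a form $\eta_0+d\xi_\lambda$ which is positive on the fibers. Over the collar take $\xi_\lambda=0$. Over a disk of regular values take the area form of $T^2$. Around a singular fiber take a K\"ahler form with the same integrals as $\eta_0$ on the components. For a subordinate partition of unity $\{\phi_\lambda\}$, the form
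\[
\eta=\eta_0+d\Bigl(\sum_\lambda(\phi_\lambda\circ f)\,\xi_\lambda\Bigr)
\]
satisfies (a) and (b). We achieve (c) by adding exact forms which vanish on the fibers.

In the Tate model of a nodal fiber consider the holomorphic form
\[
\Psi=dq\wedge\frac{dw}{w}=dw'\wedge dw.
\]
It vanishes on the fibers. The model retracts onto the nodal fiber, so $\Imag\Psi=d\xi$ for a $1$-form $\xi$ which is closed on the fibers. On the plane $w'=\pm\overline w$, the form $\Imag\Psi$ is $\pm2$ times the standard area form of the $w$-plane. Recall that when two of our thimbles share a node, exactly one of them is oriented by $w$. So one of the forms $\pm\Imag\Psi$ is positive on all branches of $S$ through the node. With this sign, add $\pm C\,d((\phi\circ f)\xi)$ to $\eta$, where $\phi$ is a cutoff function equal to $1$ near the critical value. The form $\Imag\Psi$ vanishes on complex lines, so (a) and (b) still hold. For large $C$, the new form is positive on the thimbles near the node.

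What remains of $\Theta_i\setminus\{r>1\}$ lies over a compact arc $\gamma_i'\subset\gamma_i$ of regular values. Take a thin strip $W$ around a slightly longer arc, disjoint from $\{r\ge2\}$ and from the other paths. Parallel transport gives $f^{-1}(W)=W\times T^2$. If $t$ is a parameter on $\gamma_i$ increasing towards $\partial\D$, then $\Theta_i$ is oriented by $-dt\wedge dm$. Choose a compactly supported function $\phi$ on $W$ with $d\phi/dt\le0$ on $\gamma_i\setminus\{r>1\}$ and $d\phi/dt<0$ on $\gamma_i'$. The form $d\phi\wedge dm$ vanishes on the fibers. It is nonnegative on $\Theta_i\setminus\{r>1\}$ and positive over $\gamma_i'$. Adding a large multiple of it, for each $i\in I$, gives (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:form}]
By (b) and \eqref{equation:collar}, the form $\eta$ extends to $Y$ by $d\theta\wedge ds$ on $V$. We extend $\Omega$ from $V$ to $Y$ by setting
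\[
\Omega=f^*\omega_{\D}-\chi(r)\,dr\wedge dm\qquad\text{on }E_0.
\]
Here $\omega_{\D}$ is an area form on $\D$ equal to $k\,dr\wedge dl$ on the collar. The function $\chi$ is zero outside $\{r>1\}$, positive on $\{r>1\}$, and equal to $1$ near $r=3$. The form $\Omega$ is closed, and $\Omega^2=0$.

We claim that $\Omega\wedge\eta>0$ away from the critical points of $f$, provided $\chi$ is small enough on $[1,2]$. This is clear on $V$. On $\{2\le r\le 3\}$ we have
\[
\Omega\wedge\eta=k(1+\chi)\,dr\wedge dl\wedge dm\wedge ds.
\]
On the rest of $E_0$ it follows from (a) and the smallness of $\chi$.

Put $\omega=\eta+C\Omega$. On a fixed neighborhood of the critical points, $\omega$ tames the complex structure for every $C\ge0$. Outside this neighborhood, $\omega^2=\eta^2+2C\,\Omega\wedge\eta>0$ for large $C$. So $\omega$ is symplectic, and it is positive on each $A_i$ by (a). Finally, $\Omega$ is nonnegative on $S$, and it vanishes on $S$ exactly along the compact set $\bigcup_{i\in I}\Theta_i\setminus\{r>1\}$. There $\eta$ is positive by (c). Hence $\omega$ is positive on $S$ for large $C$.
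\end{proof}

\section{Infinitely many smooth structures}\label{section:SW}

Let $\overline{X}_n$ be the universal cover of $X_n$. It has $b_2^+=3$, so its Seiberg--Witten invariant involves no choice of chamber. Let $\nu_n$ be as in the table of Section~\ref{section:Construction}.

\begin{theorem}\label{theorem:SW}
The manifold $\overline{X}_n$ has exactly four basic classes. They are $\pm\kappa_1\pm\kappa_2$, for rational classes $\kappa_1,\kappa_2$ with $\kappa_1^2=\kappa_2^2=d$ and $\kappa_1\cdot\kappa_2=0$. The absolute values of their invariants are $1,1,\nu_n,\nu_n$.
\end{theorem}

The proof uses two formulas of Fintushel and Stern.

\begin{proposition}[{Fintushel and Stern~\cite[\S3]{FS-links}}]\label{proposition:link-surgery}
Let $N$ be the exterior of a two-component link $L\subset S^3$, with meridians $\mu_1,\mu_2$, and put $T_i=[\mu_i\times S^1]$. Then the Seiberg--Witten invariant of $E_0\cup(N\times S^1)\cup E_0$ is $\pm\Delta_L(e^{2T_1},e^{2T_2})$, where $\Delta_L$ is the symmetrized Alexander polynomial.
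\end{proposition}

The formula is stated in \cite{FS-links} for particular gluing maps. The choice does not matter, because every orientation-preserving diffeomorphism of $\partial E_0$ extends over $E_0$ \cite[\S8.3]{GS}.

\begin{proposition}[{Fintushel and Stern~\cite[\S8]{FS-blowdown}}]\label{proposition:blow-down}
Let $M$ be a closed $4$-manifold with $b_2^+>1$ containing $C_p$ with simply connected complement, and let $M'$ be the rational blow-down. Identify $H^2(M';\mathbb{Q})$ with the orthogonal complement of the chain.
\begin{enumerate}[\upshape(a)]
\item Every characteristic class $\kappa'$ of $M'$ is the projection of a characteristic class $\kappa$ of $M$ with $(\kappa|_{C_p})^2=1-p$. For each such $\kappa$, we have $\SW_{M'}(\kappa')=\pm\SW_M(\kappa)$.
\item A characteristic class of $M$ with values $\pm p,0,\dotsc,0$ on the spheres of the chain projects to a characteristic class of $M'$.
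\end{enumerate}
\end{proposition}

We first compute the corners of the Alexander polynomial.

\begin{lemma}\label{lemma:Alexander}
Up to a unit, $\Delta_{L_n}(x,y)$ is a polynomial of degree $k-1$ in each variable. The coefficients of $1$ and $(xy)^{k-1}$ are $\pm1$. The coefficients of $x^{k-1}$ and $y^{k-1}$ are $\pm\nu_n$.
\end{lemma}

\begin{proof}
The surface $F$ retracts onto the graph $\Gamma=\{|u|=1\}$, on which $z^k=\cos2\pi\theta_1$. This graph has two vertices, at $\theta_1=\pm\frac14$. It has $2k$ edges $e_j$, where $e_j$ lies over the segment $[0,\zeta^j]$. Let $\Lambda_0$ and $\Lambda_1$ be the groups of cycles supported on the even and on the odd edges. Both have rank $k-1$, the map $\rho$ exchanges them, and $\Lambda_1=H_1(P)$.

Cutting $F$ into $P$ cuts each even edge at its midpoint. So a cycle $a\in\Lambda_0$ splits into two relative cycles $a^\pm\in H_1(P,\partial P)$, passing through the vertices $\theta_1=\pm\frac14$. If $a=e_{j+1}-e_{j-1}$ with $j$ odd, then $a^\pm$ can be moved to an arc which crosses $e_j$ once and misses the other odd edges. These arcs generate $H_1(P,\partial P)=\operatorname{Hom}(\Lambda_1,\Z)$. Hence both maps $a\mapsto a^\pm$ are isomorphisms.

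Let $\var:H_1(P,\partial P)\to H_1(P)$ be the variation $a\mapsto\psi(a)-a$. Each $\sigma_j$ occurs in just one factor of \eqref{equation:braid}. Order the circles $a_j$ as the twists are performed. In this basis and its dual, $\var$ is triangular, and its diagonal entries are the exponents in \eqref{equation:braid} up to sign. Thus $\det\var=\pm\nu_n$. So the endomorphisms
\[
R_\pm(a)=\rho\var(a^\pm)
\]
of $\Lambda_0$ have determinant $\pm\nu_n$.

On the universal abelian cover of $N^0$, the functions $\theta_1,\theta_2$ are real valued. The deck transformations $x$ and $y$ add $1$ to $\theta_1$ and to $\theta_2$ respectively. Let $\widehat F=\{\theta_1+\theta_2=0\}$. The preimage of $P$ in $\widehat F$ consists of the disjoint copies $\{j<\theta_1<j+1\}$, so $\psi$ has a lift $\widehat\psi$ supported in them. Regluing by $\widehat\psi$ along all translates of $\widehat F$ gives the universal abelian cover $\widehat N$ of $N$.

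Lift $\Lambda_0$ to $\widehat F$ with center $(\theta_1,\theta_2)=(0,0)$, and lift $\Lambda_1$ with center $(\frac12,-\frac12)$. The preimage of $\Gamma$ is an infinite string of vertices in which neighbors are joined by $k$ edges. So $H_1(\widehat F)=(\Lambda_0\oplus\Lambda_1)\otimes\Z[(x^{-1}y)^{\pm1}]$. For $a\in\Lambda_0$ and $b\in\Lambda_1$ we have
\[
\widehat\psi(a)=a+\var(a^+)+x^{-1}y\var(a^-),\qquad \widehat\psi(b)=\psi(b).
\]
Flowing from $\widehat F$ to the next translate adds $(\frac12,\frac12)$ to $(\theta_1,\theta_2)$. It therefore carries $a$ to $y\rho(a)$ and $b$ to $x\rho(b)$. It follows that the $\Z[x^{\pm1},y^{\pm1}]$-module $H_1(\widehat N)$ is generated by $\Lambda_0\oplus\Lambda_1$, with defining relations
\[
a=y\rho(a)+xR_+(a)+yR_-(a),\qquad b=x\rho\psi(b).
\]
The second relation eliminates $\Lambda_1$. Hence, up to a unit,
\[
\Delta_{L_n}(x,y)=\det\bigl(1-xR_+-yR_--xy\,\rho\psi\rho\bigr),
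\]
a determinant of size $k-1$. Up to sign, its corner coefficients are $1$, $\det R_+$, $\det R_-$, and $\det(\rho\psi\rho)=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:SW}]
The double cover $\overline Z=\overline Y\sharp 2c\,\overline{\mathbb{CP}^2}$ contains two disjoint lifts of $C_p$. By Proposition~\ref{proposition:pi_1}, their complement is simply connected, and $\overline X_n$ is obtained by blowing down both.

Let $S_1',S_2'$ be the lifts of $S'$. Each has its section in one copy of $E_0$ and all of its thimbles in the other. The classes $T_1,T_2$ are the fibers of the two copies. With suitable numbering and signs we therefore have $T_i\cdot S_j'=\delta_{ij}$. Of the $2c$ exceptional classes, $c$ have intersection number $2$ with $S_1'$ and $0$ with $S_2'$, and for the other $c$ the roles are reversed. Denote by $\varepsilon_{i1},\dotsc,\varepsilon_{ic}$ those meeting $S_i'$. The $T_i$ and the $\varepsilon_{ij}$ are orthogonal to all $(-2)$-spheres of the two chains.

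By Proposition~\ref{proposition:link-surgery}, Lemma~\ref{lemma:Alexander}, and the blow-up formula, every basic class of $\overline Z$ has the form
\[
\kappa=n_1T_1+n_2T_2+\sum_{i,j}\pm\varepsilon_{ij},\qquad |n_1|,|n_2|\le k-1.
\]
Its invariant is, up to sign, the corresponding coefficient of $\Delta_{L_n}$. The restriction of $\kappa$ to the $i$-th chain has square
\[
-\frac{p-1}{p^2}\,(\kappa\cdot S_i')^2.
\]
This equals $1-p$ exactly when $|\kappa\cdot S_i'|=p=k-1+2c$. That holds for both chains exactly when
\[
\kappa=\pm\Bigl((k-1)T_1+\sum_j\varepsilon_{1j}\Bigr)\pm\Bigl((k-1)T_2+\sum_j\varepsilon_{2j}\Bigr).
\]
These four classes correspond to the four corners in Lemma~\ref{lemma:Alexander}. By two applications of Proposition~\ref{proposition:blow-down}, their projections are precisely the basic classes of $\overline X_n$, and the invariants agree up to sign. The projections $\kappa_1,\kappa_2$ of the two brackets are orthogonal, and each has square $-c+(p-1)=d$.
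\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By \eqref{equation:invariants}, Proposition~\ref{proposition:pi_1}, and Theorem~\ref{theorem:symplectic}, the manifold $X_n$ is symplectic with $b_2^+=1$, $K^2=d$, and $\pi_1=\Z/2\Z$. Its universal cover has $b_2^+=3$ and $K\ne0$, so $K\cdot[\omega]>0$ by Taubes~\cite{Taubes}.

A diffeomorphism $X_n\to X_{n'}$ preserves orientation, since the signature is nonzero, and it lifts to the universal covers. Theorem~\ref{theorem:SW} then gives $\nu_n=\nu_{n'}$, so $n=n'$.

Suppose that $X_n$ contains a smoothly embedded $(-1)$-sphere. It lifts to $\overline X_n$. The reflection in its class $\varepsilon$ is induced by a diffeomorphism, and it changes each characteristic class by a nonzero multiple of $\varepsilon$. But the difference of two distinct basic classes of $\overline X_n$ has square $4d$ or $8d$, which is positive. So $X_n$ is minimal.

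Suppose that $X_n$ has a complex structure inducing the given orientation. It is then a minimal surface with $c_1^2>0$ and $\pi_1\neq1$, hence of general type~\cite{BHPV}. So $\overline X_n$ is also a minimal surface of general type, and its only basic classes are $\pm K$ \cite{FM}. This contradicts Theorem~\ref{theorem:SW}. A complex structure inducing the opposite orientation would have $c_1^2=48-5d$ and $c_2=12-d$. It would be of general type with $c_1^2\ge3c_2$, hence a ball quotient~\cite{BHPV}. This is impossible because $\pi_1$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main2}]
Put $d=9-b_2^-(M)$. Both $M$ and $X_n$ have signature $d-8$, which is not divisible by $8$. So their intersection forms are odd and indefinite, and therefore isomorphic. Their universal covers have signature $2(d-8)$, so they are not spin, by Rokhlin's theorem. Thus $M$ and $X_n$ have the same $w_2$-type. A closed oriented $4$-manifold with finite cyclic fundamental group is determined up to homeomorphism by that group, the intersection form, the $w_2$-type, and the Kirby--Siebenmann invariant~\cite[Theorem~C]{HK}. The last invariant vanishes for smooth manifolds. Hence $M$ is homeomorphic to every $X_n$.
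\end{proof}

\begin{remarks}
\begin{enumerate}[1.]
\item We do not decide whether the manifold $Z_{151,4}$ of \cite{Park} has a complex structure. Theorem~\ref{thm-main2} shows that infinitely many minimal symplectic manifolds homeomorphic to it have none.

\item The proof uses the double cover in an essential way. It leaves open the finiteness question for simply connected manifolds with $b_2^+=1$ and $K^2>0$. It also does not reach $K^2\ge7$.
\end{enumerate}
\end{remarks}

\begin{thebibliography}{99}

\bibitem{AP} A. Akhmedov and B. D. Park, \emph{Exotic smooth structures on small $4$-manifolds with odd signatures}, Invent. Math. \textbf{181} (2010), 577--603.

\bibitem{Barlow} R. Barlow, \emph{Some new surfaces with $p_g=0$}, Duke Math. J. \textbf{51} (1984), 889--904.

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters, and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

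\bibitem{Baykur} R. \.{I}. Baykur, \emph{Small exotic $4$-manifolds with signature zero}, arXiv:2611.39081.

\bibitem{BSS} R. \.{I}. Baykur, A. Stipsicz, and Z. Szab\'o, \emph{Smooth structures on four-manifolds with finite cyclic fundamental groups}, arXiv:2406.09007.

\bibitem{BKZ} M. Beke, L. Koltai, and S. Zampa, \emph{New exotic four-manifolds with $\Z/2\Z$ fundamental group}, arXiv:2312.08452.

\bibitem{BKL} J. Birman, K. H. Ko, and S. J. Lee, \emph{A new approach to the word and conjugacy problems in the braid groups}, Adv. Math. \textbf{139} (1998), 322--353.

\bibitem{FS-blowdown} R. Fintushel and R. Stern, \emph{Rational blowdowns of smooth $4$-manifolds}, J. Differential Geom. \textbf{46} (1997), 181--235.

\bibitem{FS-links} R. Fintushel and R. Stern, \emph{Knots, links, and $4$-manifolds}, Invent. Math. \textbf{134} (1998), 363--400.

\bibitem{FS-node} R. Fintushel and R. Stern, \emph{Double node neighborhoods and families of simply connected $4$-manifolds with $b^+=1$}, J. Amer. Math. Soc. \textbf{19} (2006), 171--180.

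\bibitem{FM} R. Friedman and J. Morgan, \emph{Algebraic surfaces and Seiberg--Witten invariants}, J. Algebraic Geom. \textbf{6} (1997), 445--479.

\bibitem{Gieseker} D. Gieseker, \emph{Global moduli for surfaces of general type}, Invent. Math. \textbf{43} (1977), 233--282.

\bibitem{Gompf} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995), 527--595.

\bibitem{GS} R. Gompf and A. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{HK} I. Hambleton and M. Kreck, \emph{Cancellation, elliptic surfaces and algebraic structures on certain four-manifolds}, J. Reine Angew. Math. \textbf{444} (1993), 79--100.

\bibitem{KLP} J. Keum, Y. Lee, and H. Park, \emph{Construction of surfaces of general type from elliptic surfaces via $\mathbb{Q}$-Gorenstein smoothing}, Math. Z. \textbf{272} (2012), 1243--1257.

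\bibitem{LLP} A. Levine, T. Lidman, and L. Piccirillo, \emph{New constructions and invariants of closed exotic $4$-manifolds}, arXiv:2307.08130.

\bibitem{MT} C. McMullen and C. Taubes, \emph{$4$-manifolds with inequivalent symplectic forms and $3$-manifolds with inequivalent fibrations}, Math. Res. Lett. \textbf{6} (1999), 681--696.

\bibitem{Park} H. Park, \emph{A complex surface of general type with $p_g=0$, $K^2=4$, and $\pi_1=\Z/2\Z$}, arXiv:0910.3476.

\bibitem{SS} A. Stipsicz and Z. Szab\'o, \emph{An exotic smooth structure on $\mathbb{CP}^2\sharp6\overline{\mathbb{CP}^2}$}, Geom. Topol. \textbf{9} (2005), 813--832.

\bibitem{Symington} M. Symington, \emph{Symplectic rational blowdowns}, J. Differential Geom. \textbf{50} (1998), 505--518.

\bibitem{Szabo} Z. Szab\'o, \emph{Three minimal surfaces with $p_g=0$ and $(K^2,|\pi_1|)=(8,875),(6,1),(5,1)$}, arXiv:2612.39521.

\bibitem{Taubes} C. Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. \textbf{2} (1995), 9--13.

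\end{thebibliography}

\end{document}
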